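\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Exceptional Tate classes and supersingular primes]{Exceptional Tate classes on $A$-motives of K3 type and supersingular primes of Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Anderson motives, Tate classes, Drinfeld modules, supersingular reduction.}
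\subjclass[2020]{Primary: 11G09; Secondary: 11R58, 11G50}

\begin{abstract}
We show that $A$-motives of K3 type of any rank over a global function field acquire new Tate classes at infinitely many places, and deduce that in characteristic two every Drinfeld module of rank two has infinitely many supersingular places. The main tool is the error made in truncating a Frobenius invariant Laurent series.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global function field with field of constants $\Fq$, let $\infty$ be a place of $K$, and let $A$ be the ring of functions regular away from $\infty$. Throughout, $L$ is a finite extension of $K$, and Drinfeld modules over $L$ have generic characteristic, given by the inclusion $A\subset L$. Elkies \cite{elkies1,elkies2} proved that an elliptic curve over a number field with a real place has infinitely many supersingular primes. For $A=\Fq[T]$, $L=K$ and $q$ odd, Brown \cite{brown} carried this argument over to Drinfeld modules of rank two outside an exceptional class, and David \cite{david} improved his estimates. Some exceptions are needed: Poonen \cite{poonen} found Drinfeld modules without any supersingular prime. His obstruction is that Frobenius may never have trace zero on a torsion module. It disappears for rank two in characteristic two, where the identity has trace zero. This leaves the following case of Elkies' problem, which to our knowledge has remained open.

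\begin{problem}\label{prob:ss}
Let $q$ be even. Does every Drinfeld $A$-module of rank two over $L$ have supersingular reduction at infinitely many places?
\end{problem}

We approach it through a more general question. Charles \cite{charles} showed that two elliptic curves over any number field become geometrically isogenous modulo infinitely many primes. He viewed this as a case of an arithmetic Noether--Lefschetz principle for motives with Hodge number $h^{2,0}=1$. The principle was then established for abelian surfaces with real multiplication \cite{st} and for K3 surfaces \cite{sstt,tayou}, by arithmetic intersection theory on Shimura varieties. To state its counterpart for Anderson motives \cite{anderson,hj} we need some notation.

For a field $k\supset\Fq$, write $A_k=A\otimes_{\Fq}k$, let $K_k$ be its field of fractions, and let $\sigma$ act as the identity on $A$ and as the $q$-th power map on $k$. Let $J$ be the kernel of the multiplication map $A_L\to L$. Fix a non-constant $t\in A$ and denote its image in $L$ by $\theta$. An \emph{$A$-motive} of rank $r$ over $L$ is a projective $A_L$-module $M$ of rank $r$ with a $\sigma$-semilinear endomorphism $\tau$ of $E=M\otimes_{A_L}K_L$, such that the $A_L$-module $M'$ spanned by $\tau M$ agrees with $M$ at all maximal ideals other than $J$. We say that $M$ is \emph{of K3 type} if
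\begin{itemize}
\item[(a)] $\dim_L (M+M')/M\le 1$;
\item[(b)] $M\otimes_{L[t]}L((1/t))$ contains an $L[[1/t]]$-lattice which is spanned by its image under $\tau$;
\item[(c)] there is a quadratic form $Q\colon E\to K_L$ with $Q(\tau x)=\sigma Q(x)$, whose polar form $B(x,y)=Q(x+y)-Q(x)-Q(y)$ is non-degenerate.
\end{itemize}
Condition (a) corresponds to $h^{2,0}\le 1$. Condition (b) says that $M$ is pure of weight zero. (If a lattice has the stated property for a power $\tau^s$, then the span of its first $s$ translates has it for $\tau$.)

A \emph{Tate class} is an element of $E\otimes_{K_L}K_{\overline L}$ fixed by $\tau$. The Tate classes form a $K$-vector space of some dimension $\rho(M)\le r$. In an $L[t]$-basis of $M$, the actions of $\tau$ and $A$ are given by finitely many matrices, so $M$ can be reduced modulo all but finitely many places $v$ of $L$. We write $\rho_v(M)$ for the dimension of the space of Tate classes of the reduction, over an algebraic closure of the residue field.

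\begin{problem}\label{prob:k3}
Let $M$ be of K3 type with $\rho(M)<r$. Is $\rho_v(M)>\rho(M)$ for infinitely many $v$?
\end{problem}

We answer Problem \ref{prob:k3} affirmatively for all $A$, $L$ and $r$, with a lower bound for the number of such places (see Theorem \ref{thm:main}). Nothing is assumed about the places of bad reduction or about uniformizability. A positive answer to Problem \ref{prob:ss} follows from the case $r=4$ (see Corollary \ref{cor:ss}).

As in \cite{charles,st,sstt}, the proof compares a global height with local contributions, and bounds the latter by counting approximate Tate classes. It uses no moduli space. Instead, in the next section we truncate the solutions of $\tau w=w$ at $\infty$. The truncation fails to be a Tate class by a single number $\eps(w)$, which is $\Fq$-linear in $w$. The underlying view of $M$, as a subspace of a space of Laurent series that is almost stable under Frobenius, goes back to Drinfeld (see \cite{ding}). In Section \ref{sec:three} we show that the numbers $\eps(w)$ have many prime divisors.

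\section{A linear form on the solutions at infinity}\label{sec:two}

In this section $M$ is a non-zero $A$-motive satisfying (a) and (b). We identify $M$ with $L[t]^R$, where $R=r[K:\Fq(t)]$. Then $\tau x=\Phi x^{(1)}$ for some $\Phi\in\GL_R(L(t))$, where $x^{(1)}$ is obtained by raising the coefficients of $x$ to the $q$-th power. By (b) we have $\deg_t\det\Phi=0$. Hence $(M+M')/M$ and $(M+M')/M'$ have the same dimension, which is $0$ or $1$, and $t$ acts on both as $\theta$. Therefore
\begin{equation}\label{eq:Phi}
\det\Phi\in L^\times \quad\text{and}\quad \Phi=\Phi_0+\frac{\Phi_1}{t-\theta},
\end{equation}
where $\Phi_0$ has entries in $L[t]$, $\Phi_1$ has entries in $L$, and $\Phi_1=0$ if and only if $M=M'$.

Let $L^s$ be a separable closure of $L$, and put $G=\Gal(L^s/L)$ and $\cV=L^s((1/t))^R$. Let $M_s$ and $M'_s$ be the $L^s$-spans of $M$ and $M'$ in $\cV$, and let $\cL$ be the $L^s[[1/t]]$-span of the lattice in (b). Define
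$$V=\{w\in\cV : \tau w=w\} \quad\text{and}\quad \Lambda=V\cap\cL.$$
We use the following standard form of Lang's theorem \cite{lang}: for every $\Theta\in\GL_R(L^s[[1/t]])$ the equation $\Theta X^{(1)}=X$ has a solution $X\in\GL_R(L^s[[1/t]])$. (Lang's theorem gives the constant term, and the other coefficients are found from Artin--Schreier equations.) It shows that $\Lambda$ has an $\Fq[[1/t]]$-basis $\omega_1,\dots,\omega_R$ which is also a basis of $\cL$. Put $\cB=\{t^j\omega_i : j\in\mathbb{Z},\ 1\le i\le R\}$. Every $x\in\cV$ has a unique convergent expansion $x=\sum_{e\in\cB}x_e e$ with $x_e\in L^s$, and $\tau x=\sum_{e}x_e^q e$.

Choose $a\ge 1$ with $M_s\cap t^{-a}\cL=0$ and $M_s+t^a\cL=\cV$. The image of $M_s\cap t^a\cL$ in the finite-dimensional space $t^a\cL/t^{-a}\cL$ has a complement spanned by elements of $\cB$. Thus there is a subset $\cB_0\subset\cB$ whose closed $L^s$-span $\cV_0$ satisfies
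$$t^{-a}\cL\subset\cV_0\subset t^a\cL \quad\text{and}\quad \cV=M_s\oplus\cV_0.$$
We write $x=x^++x^-$ with $x^+\in M_s$ and $x^-\in\cV_0$, and put $\Lambda_0=V\cap\cV_0$. Note that $\tau\cV_0\subset\cV_0$. We replace $L$ by a finite separable extension so that $G$ acts trivially on the finite group $t^a\Lambda/t^{-a}\Lambda$. Then $\cV_0$ is $G$-stable, and $x\mapsto x^\pm$ commutes with $G$.

The vectors $e^+$ with $e\in\cB\setminus\cB_0$ form a basis of $M_s$. So the vectors $\tau(e^+)$ span $M_s'$, and since $\tau(e^+)\equiv e \pmod{\cV_0}$ we get $M'_s\cap\cV_0=0$. For $w\in V$ we have
\begin{equation}\label{eq:trunc}
\tau(w^+)-w^+=w^--\tau(w^-)\in (M_s+M_s')\cap\cV_0.
\end{equation}

\begin{lemma}\label{lem:trivial}
If $M=M'$, then $\rho(M)>0$.
\end{lemma}
\begin{proof}
The intersection in (\ref{eq:trunc}) is zero, so $w^+$ is a non-zero Tate class for every $w\in V\setminus\Lambda_0$.
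\end{proof}

\emph{For the rest of this section we assume that $\rho(M)=0$.} Then $M\neq M'$. Neither module contains the other and they differ only at $J$, so $r\ge2$. Choose $y\in(M+M')\setminus M$ and put $c=y^-$. The vector $c$ is fixed by $G$, spans $(M_s+M_s')\cap\cV_0$, and satisfies $(t-\theta)c\in L[t]^R$. By (\ref{eq:trunc}) we can define $\eps\colon V\to L^s$ by
\begin{equation}\label{eq:eps}
\tau(w^+)-w^+=\eps(w)\,c.
\end{equation}
This map is $\Fq$-linear and $G$-equivariant. Since $\rho(M)=0$, its kernel is $\Lambda_0$.

\begin{lemma}\label{lem:rec}
Let $\cB_1$ be the finite set of $e\in\cB_0$ with $te\notin\cB_0$. For $w\in V$ write $w^-=\sum_{e\in\cB_0}w^-_e e$. Then
\begin{align}
w^-_e-(w^-_e)^q&=\eps(w)\,c_e \qquad (e\in\cB_0),\label{eq:AS}\\
(tw)^+&=t\,w^++\sum_{e\in\cB_1}w^-_e\,(te)^+,\label{eq:recplus}\\
\eps(tw)&=\theta\,\eps(w)+\sum_{e\in\cB_1}w^-_e\,\eps(te).\label{eq:receps}
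\end{align}
\end{lemma}
\begin{proof}
The first identity is (\ref{eq:trunc}) in coordinates. The second is obtained by projecting $tw=tw^++tw^-$ to $M_s$. For the third, reduce (\ref{eq:recplus}) modulo $M_s'$. By (\ref{eq:eps}) we have $u^+\equiv-\eps(u)c$ for all $u\in V$. Moreover $t$ acts on $(M_s+M_s')/M_s'$ as $\theta$, and $c\notin M_s'$ because $M_s'\cap\cV_0=0$.
\end{proof}

For a place $v$ of $L$, let $\deg v$ be the degree of its residue field over $\Fq$. We put $|x|_v=q^{-\deg v\cdot\ord_v x}$ for $x\in L$, and fix an extension of $|\cdot|_v$ to $L^s$. Logarithms are to the base $q$, and $\log^+=\max(\log,0)$. Implied constants may depend on $M$, on $L$ and on the choices made above.

\begin{lemma}\label{lem:good}
There is a finite set $S$ of places of $L$, containing the poles of $\theta$, such that the following holds for $v\notin S$. We have $|\eps(w)|_v\le1$ for all $w\in V$, and if $|\eps(w)|_v<1$ for some $w\in V\setminus\Lambda_0$, then $\rho_v(M)>0$.
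\end{lemma}
\begin{proof}
For $x\in\cV$ let $\deg x$ be the largest degree in $t$ of an entry of $x$. We first show that the leading coefficients, in $(L^s)^R$, of the vectors $w^+$ with $w\in V\setminus\Lambda_0$ form a finite set. The group $\{w\in V:\deg w\le0\}/\{w\in V:\deg w<0\}$ is finite, and multiplication by $t$ preserves leading coefficients. So the non-zero elements of $V$ have only finitely many leading coefficients. Let $\delta$ be an upper bound for the degree on $\cV_0$. If $\deg w>\delta$, then $w$ and $w^+$ have the same leading coefficient. The elements with $\deg w\le\delta$ lie in finitely many cosets of $\Lambda_0$, and so give finitely many vectors $w^+$.

Now choose $S$ such that for $v\notin S$ the following hold:
\begin{itemize}
\item the reduction of $M$ at $v$ is defined;
\item $\theta$, the numbers $c_e$ and $\eps(te)$, and the coefficients of $(te)^+$ and of $(t-\theta)c$ are $v$-integral, for all $e\in\cB_1$;
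\item the finitely many leading coefficients above are $v$-integral and have non-zero reduction.
\end{itemize}
Every element of $V$ is of the form $t^nu$ with $n\ge0$ and $u\in\Lambda_0$, and then $u^+=0$ and $\eps(u)=0$. By induction on $n$, Lemma \ref{lem:rec} shows that $\eps(w)$ and $w^+$ are $v$-integral for all $w\in V$. If $w\notin\Lambda_0$, the reduction of $w^+$ is non-zero. If also $|\eps(w)|_v<1$, this reduction is a Tate class by (\ref{eq:eps}).
\end{proof}

At the poles of $\theta$ the situation is different.

\begin{lemma}\label{lem:unbounded}
If $|\theta|_v>1$, then $|\eps|_v$ is unbounded on $V$.
\end{lemma}
\begin{proof}
Suppose that it is bounded. By (\ref{eq:AS}), the numbers $|w^-_e|_v$ with $w\in V$ and $e\in\cB_1$ are then bounded. By (\ref{eq:recplus}) and the ultrametric inequality, the coefficients of $(t^nw)^+$ are bounded independently of $n\ge0$. Since $w-t^{-n}(t^nw)^+\in t^{-n}\cV_0$, every $w\in V$ has bounded coefficients.

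Let $\Psi$ be the matrix with columns $\omega_1,\dots,\omega_R$, so that $\Phi\Psi^{(1)}=\Psi$. By (\ref{eq:Phi}) we can choose a non-zero $\gamma\in L^s$ with $\gamma=\gamma^q\det\Phi$. Then $\gamma^{-1}\det\Psi$ is fixed by Frobenius, so it lies in $\Fq((1/t))^\times$. Hence $(\det\Psi)^{-1}$ has bounded coefficients. The series with bounded coefficients form a ring which is stable under Frobenius, so $\Phi=\Psi(\Psi^{(1)})^{-1}$ has bounded coefficients. But by (\ref{eq:Phi}) the coefficient of $t^{-j-1}$ in $\Phi$ is $\theta^j\Phi_1$ for $j\ge0$, and $\Phi_1\ne0$. This is a contradiction.
\end{proof}

For $n\ge a$ define
$$W_n=t^n\Lambda/\Lambda_0 \quad\text{and}\quad N_n=\#W_n.$$
The $W_n$ form an increasing sequence of finite $\Fq[G]$-modules on which $\eps$ is injective. With $b=q^{[K:\Fq(t)]}$ we have $N_n=N_a\,b^{r(n-a)}$.

\begin{proposition}\label{prop:growth}
For each place $v$ we have $\log^+|\eps(w)|_v=O(n)$, uniformly for $w\in W_n$. Moreover
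\begin{equation}\label{eq:mass}
\frac1{N_n}\sum_v\ \sum_{0\ne w\in W_n}\log^+\frac1{|\eps(w)|_v}=[L:\Fq(\theta)]\,n+O(1).
\end{equation}
\end{proposition}
\begin{proof}
Write $h_v(w)=\log^+|\eps(w)|_v$ and $\alpha_v=\log^+|\theta|_v$. Both vanish for $v\notin S$, so let $v\in S$. By (\ref{eq:AS}) and (\ref{eq:receps}) there is a constant $\beta\ge0$ such that
$$\log|\eps(tw)-\theta\eps(w)|_v\le \frac{\beta}{2}+\frac{h_v(w)}{q}\qquad\text{for all } w\in V.$$
Since $q\ge2$, it follows that $h_v(tw)\le\max(h_v(w),\beta)+\alpha_v$. By induction, $h_v\le\alpha_vn+O(1)$ on $W_n$.

Assume that $\alpha_v>0$. The same estimate shows that $h_v(tw)=h_v(w)+\alpha_v$ whenever $h_v(w)>\beta$. By Lemma \ref{lem:unbounded} there are $n_0\ge a$ and $u\in t^{n_0}\Lambda$ with $h_v(u)>\beta$. Then $h_v(t^ju)=h_v(u)+j\alpha_v$ for all $j\ge0$. For $1\le j\le n-n_0$, the elements of $W_n$ with $h_v<h_v(u)+j\alpha_v$ form an $\Fq$-subspace. It contains no non-trivial linear combination of $t^ju,\dots,t^{n-n_0}u$, so its codimension is at least $n-n_0-j+1$. The mean of $h_v$ over $W_n$ is therefore at least
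$$\alpha_v\sum_{j=1}^{n-n_0}\left(1-q^{-(n-n_0-j+1)}\right)\ge\alpha_v(n-n_0-1).$$

Thus the mean of $h_v$ over $W_n$ is $\alpha_vn+O(1)$ for every $v\in S$. We have $\sum_v\alpha_v=[L:\Fq(\theta)]$. The product of the numbers $\eps(w)$ with $0\neq w\in W_n$ is fixed by $G$, so it lies in $L^\times$. The product formula now gives (\ref{eq:mass}).
\end{proof}

The quadratic form is needed only in the next lemma, where it forces the Galois orbits in $W_n$ to be small. Put
$$\lambda_v(n)=\max_{0\ne w\in W_n}\log^+\frac1{|\eps(w)|_v}.$$

\begin{lemma}\label{lem:liouville}
Assume that $M$ also satisfies \textup{(c)}. There is a constant $C$ such that, with $D_n=Cn^2b^{(r-1)n}$, the following holds for all $n\ge a$. We have $\lambda_v(n)\le D_n$ for every $v$. If $v\notin S$ and $\lambda_v(n)>0$, then $\deg v\le D_n$.
\end{lemma}
\begin{proof}
The space $V$ has dimension $r$ over the completion $K_\infty=A\otimes_{\Fq[t]}\Fq((1/t))$. Let $|\cdot|$ be the normalized absolute value of $K_\infty$, so that $|t|=b$. The form $Q$ extends to $\cV$, with values in $A\otimes_{\Fq[t]}L^s((1/t))$. On $V$ its values are fixed by $\sigma$, so they lie in $K_\infty$. This gives a $G$-invariant quadratic form $Q\colon V\to K_\infty$. Its polar form is non-degenerate because $V$ spans $\cV$.

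Let $\mu$ be the Haar measure on $V$ with $\mu(\Lambda)=1$. The differential $B(x,\cdot)$ of $Q$ does not vanish on the compact open set $\Lambda\setminus t^{-1}\Lambda$. By the implicit function theorem, the part of this set on which $|Q-z|\le\eta$ has measure $O(\eta)$, uniformly in $z\in K_\infty$ and $\eta>0$. By scaling, the corresponding part of $t^{-j}\Lambda\setminus t^{-j-1}\Lambda$ has measure $O(b^{(2-r)j}\eta)$. This is $O(\eta)$ for $j\ge0$, since $r\ge2$. Summing over $0\le j<n$ gives
\begin{equation}\label{eq:measure}
\mu\{x\in\Lambda:|Q(x)-z|\le\eta\}=O(n\eta+b^{-rn}).
\end{equation}

Let $w\in t^n\Lambda\setminus\Lambda_0$, and let $\Omega\subset W_n$ be the $G$-orbit of its class. For $g\in G$ and $u\in\Lambda_0$ we have
$$|Q(gw+u)-Q(w)|=|B(gw,u)+Q(u)|=O(b^n).$$
The vectors $t^{-n}(gw+u)$ form a subset of $\Lambda$ of measure $\#\Omega/N_n$, on which $Q$ differs from $Q(t^{-n}w)$ by $O(b^{-n})$. So (\ref{eq:measure}) gives $\#\Omega=O(nb^{(r-1)n})$.

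The product $\Pi=\prod_{x\in\Omega}\eps(x)$ lies in $L^\times$. By the product formula, Lemma \ref{lem:good} and Proposition \ref{prop:growth},
$$\sum_v\sum_{x\in\Omega}\log^+\frac1{|\eps(x)|_v}=\sum_{v\in S}\sum_{x\in\Omega}\log^+|\eps(x)|_v\le D_n$$
for a suitable $C$. All terms on the left are non-negative, which proves the first claim. If $v\notin S$ and $|\eps(w)|_v<1$, then $|\Pi|_v<1$, and hence $\deg v\le-\log|\Pi|_v\le D_n$.
\end{proof}

\section{Exceptional Tate classes and supersingular places}\label{sec:three}

We can now solve Problem \ref{prob:k3}.

\begin{theorem}\label{thm:main}
Let $M$ be an $A$-motive of K3 type and of rank $r\ge2$ over $L$, with $\rho(M)<r$. Then for all sufficiently large $d$,
\begin{equation}\label{eq:main}
\#\{v:\deg v\le d,\ \rho_v(M)>\rho(M)\}\gg\frac{d^{1/(r-1)}}{(\log d)^4}.
\end{equation}
\end{theorem}

It is enough to prove this over a finite extension $L_1$ of $L$. Indeed, $\rho$ and $\rho_v$ do not change, at most $[L_1:L]$ places of $L_1$ lie above a place $v$, and their degrees are at least $\deg v$. The same applies to the corollaries below.

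\begin{proof}
Suppose first that $\rho(M)=0$, so that the results of Section \ref{sec:two} apply. Put
$$m_v(n)=\frac1{N_n}\sum_{0\ne w\in W_n}\log^+\frac1{|\eps(w)|_v}.$$
For $s>0$ let $f_{v,s}(n)$ be the number of $w\in W_n$ with $|\eps(w)|_v\le q^{-s}$, including $w=0$. Then
$$m_v(n)=\int_0^{\infty}\frac{f_{v,s}(n)-1}{N_n}\,ds,$$
and the integrand vanishes for $s>\lambda_v(n)$. Since $\eps$ is additive, the elements counted by $f_{v,s}(n)$ form a subgroup of $W_n$. For $a\le k\le n$, its index in $W_n$ is at least the index in $W_k$ of its intersection with $W_k$. In other words $f_{v,s}(n)/N_n\le f_{v,s}(k)/N_k$. Integrating from $0$ to $\lambda_v(n)$, we find
\begin{equation}\label{eq:increment}
m_v(n)\le m_v(k)+\frac{\lambda_v(n)}{N_k}.
\end{equation}

By (\ref{eq:mass}) there is a fixed integer $k_0\ge1$ such that $\sum_v\big(m_v(n)-m_v(n-k_0)\big)\ge1$ for all $n\ge a+k_0$. Summing (\ref{eq:increment}) over $v$, with $k=n-k_0$, gives
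$$\sum_v\lambda_v(n)\ge N_{n-k_0}\gg b^{rn}.$$
By Lemma \ref{lem:liouville} each term on the left is at most $D_n=Cn^2b^{(r-1)n}$. So for large $n$ there are $\gg b^n/n^2$ places $v\notin S$ with $\lambda_v(n)>0$. They satisfy $\deg v\le D_n$ by Lemma \ref{lem:liouville} and $\rho_v(M)>0$ by Lemma \ref{lem:good}. Given $d$, take $n$ maximal with $D_n\le d$. Then $n=O(\log d)$ and $b^{(r-1)n}\gg d/(\log d)^2$, and (\ref{eq:main}) follows.

For the general case we describe $\rho_v$ by eigenvalues. Let $\kappa$ be the residue field at $v$, let $\kappa_j$ be its extension of degree $j$, and let $E_v$ be the reduction of $E$. The map $F_v=\tau^{\deg v}$ is a $K_\kappa$-linear automorphism of $E_v$. A Tate class defined over $\kappa_j$ lies in $\ker(F_v^j-1)\otimes K_{\kappa_j}$. On this space $\tau$ generates a semilinear action of $\Gal(K_{\kappa_j}/K)$. By Galois descent, the Tate classes defined over $\kappa_j$ have dimension $\dim\ker(F_v^j-1)$. Unipotent matrices have finite order in positive characteristic. Taking $j$ sufficiently divisible, we see that $\rho_v(M)$ is the number of eigenvalues of $F_v$ that are roots of unity, counted with algebraic multiplicity.

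Enlarge $L$ so that all Tate classes lie in $E$, and let $N$ be their $K_L$-span. Since the fixed field of $\sigma$ is $K$, the space $N$ has dimension $\rho(M)$, and $B$ is $K$-valued on Tate classes. There are two cases.

If $B$ is degenerate on $N$, then some non-zero Tate class $x$ is orthogonal to $N$. The map $B(x,\cdot)\colon E/N\to K_L$ is non-zero and intertwines $\tau$ with $\sigma$. So for all but finitely many $v$, the eigenvalue $1$ of $F_v$ has multiplicity at least $\rho(M)+1$, and (\ref{eq:main}) holds.

Otherwise $E=N\oplus N^\perp$ with $N^\perp\ne0$, and the projection to $N^\perp$ commutes with $\tau$. Let $M_1$ be the image of $M$ under this projection. Conditions (a) and (b) pass to $M_1$, and (c) holds for the restriction of $Q$. We have $\rho(M_1)=0$, so the rank of $M_1$ lies between $2$ and $r$. Moreover $\rho_v(M)=\rho(M)+\rho_v(M_1)$ for all but finitely many $v$. The first part of the proof, applied to $M_1$, gives (\ref{eq:main}).
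\end{proof}

In rank four we obtain a quantitative analogue of the theorem of Charles, valid for every $A$.

\begin{corollary}\label{cor:isog}
Let $\phi$ and $\psi$ be Drinfeld $A$-modules of rank two over $L$. For large $d$, their reductions are geometrically isogenous at $\gg d^{1/3}/(\log d)^4$ places of degree at most $d$.
\end{corollary}
\begin{proof}
We use the following standard facts from \cite{anderson,hj}. The motive $M(\phi)$ has rank two and is pure of weight $1/2$. It contains $M(\phi)'$, with quotient $A_L/J$, and its formation commutes with reduction at all but finitely many places. The contravariant functor $\phi\mapsto M(\phi)$ is fully faithful over any base field. Duals, tensor products and exterior powers of pure motives are pure, weights add in tensor products and exterior powers, and they change sign under duality.

Let $M=\Hom_{A_L}(M(\psi),M(\phi))$, with $\tau$ defined by $\tau(f)\circ\tau=\tau\circ f$. This motive has rank four and is pure of weight zero. If $z$ is a uniformizer at $J$, the elementary divisors of $M'=\Hom_{A_L}(M(\psi)',M(\phi)')$ with respect to $M$ are $z^{-1},1,1,z$. So (a) and (b) hold.

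The determinant is a $\tau$-equivariant quadratic map from $M$ to the rank one motive
$$H=\Hom_{A_L}(\wedge^2M(\psi),\wedge^2M(\phi)).$$
This motive is pure of weight zero and satisfies $H=H'$. By Lemma \ref{lem:trivial}, after enlarging $L$, it has a non-zero Tate class defined over $L$. Dividing the determinant by this class gives a form $Q$ with $Q(\tau x)=\sigma Q(x)$. The polar form of the $2\times2$ determinant is non-degenerate in every characteristic, so (c) holds.

If $\rho(M)>0$, then $\rho_v(M)>0$ for all but finitely many $v$. If $\rho(M)=0$, Theorem \ref{thm:main} gives the stated number of places with $\rho_v(M)>0$. Let $v$ be such a place, with residue field $\kappa$. Every non-zero element of $A_{\overline\kappa}$ divides a non-zero element of $A$. So a suitable $A$-multiple of a non-zero Tate class is a non-zero morphism between the motives of the two reductions over $\overline\kappa$. By full faithfulness it comes from an isogeny.
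\end{proof}

To solve Problem \ref{prob:ss}, we take for $\psi$ a module with inseparable complex multiplication. Such modules are supersingular at every place of good reduction. For $A=\Fq[T]$ this was observed by Schweizer \cite{schweizer}.

\begin{corollary}\label{cor:ss}
Let $q$ be even and let $\phi$ be a Drinfeld $A$-module of rank two over $L$. Then $\phi$ has supersingular reduction at infinitely many places. For large $d$, the number of these places of degree at most $d$ is $\gg d^{1/3}/(\log d)^4$.
\end{corollary}
\begin{proof}
The field $K^{1/2}$ is a purely inseparable quadratic extension of $K$, and $A^{1/2}$ is its ring of functions regular away from the unique place above $\infty$. After enlarging $L$, we may assume that $L\supset K^{1/2}$ and that there is a Drinfeld $A^{1/2}$-module of rank one over $L$ \cite[Chapter 7]{goss}. Its restriction $\psi$ to $A$ has rank two.

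Let $v$ be a finite place of good reduction for this rank one module, lying above the prime $\mathfrak{P}$ of $A^{1/2}$ and the prime $\mathfrak{p}$ of $A$. A rank one module in characteristic $\mathfrak{P}$ has no non-zero points of $\mathfrak{P}$-power torsion. Since $\mathfrak{p}A^{1/2}=\mathfrak{P}^2$, the reduction of $\psi$ has no non-zero $\mathfrak{p}$-torsion points, that is, it is supersingular. Supersingularity is invariant under geometric isogeny, so Corollary \ref{cor:isog} completes the proof.
\end{proof}

\begin{remark}
By Poonen's examples \cite{poonen}, the hypothesis that $q$ is even cannot be dropped from Corollary \ref{cor:ss}. For odd $q$ our method does not decide which Drinfeld modules have infinitely many supersingular places. We do not expect the lower bounds above to be sharp.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} also applies to the analogues of abelian surfaces. Let $P$ be a pure $A$-motive of rank four and weight $1/2$, with $P'\subset P$ and $P/P'\cong(A_L/J)^2$. Twist $\wedge^2P$ by the dual of the motive of a rank one Drinfeld module. Over a finite extension of $L$ the result is of K3 type and has rank six. Here $Q$ is the Pfaffian, normalized as in the proof of Corollary \ref{cor:isog}, and $\rho$ plays the role of the N\'eron--Severi rank of $P$.
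\end{remark}

\begin{remark}
There are motives of K3 type of arbitrarily large rank. Let $A=\Fq[t]$ and $Q=x_1x_2+Q_0(x_3,\dots,x_r)$, where $Q_0$ is a quadratic form over $\Fq$ with non-degenerate polar form. For $y\in L^{r-2}$, the vector $u=(t-\theta-Q_0(y),1,y)$ satisfies $Q(u)=t-\theta$. Put $M=L[t]^r$ and
$$\tau x=x^{(1)}-\frac{B(x^{(1)},u)}{t-\theta}\,u.$$
The matrix of $\tau$ is the reflection in $u$, so (a) and (c) hold. Condition (b) holds for the lattice defined by $\deg x_2\le-1$ and $\deg x_i\le0$ for $i\ne2$.
\end{remark}

\end{document}
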